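# A QUASIPOLYNOMIAL BOUND FOR THE AARONSON–AMBAINIS CONJECTURE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The *Aaronson–Ambainis conjecture* asserts that every polynomial $f\colon\{-1,+1\}^N\to[-1,1]$ of degree $d$ has a variable of influence at least $(\operatorname{Var} f/2d)^{O(1)}$. General lower bounds have so far been exponentially small in $d$. We prove a lower bound of $(\operatorname{Var} f/2d)^{O(\log 2d)}$. We also prove that the acceptance probability of any $T$-query quantum algorithm can be estimated on most inputs with $T^{O(\log T)}$ classical queries. In particular, no decision problem admits an exponential quantum speedup in query complexity on uniformly random inputs.

## 1. INTRODUCTION

How much can quantum queries help on a *typical* input? For decision problems, the known exponential speedups, such as Simon's [24], are confined to a tiny and highly structured set of inputs. At the other extreme, a quantum algorithm that is correct on *all* inputs can be simulated classically with polynomial overhead [4]. One expects the same to be true if the algorithm is correct on 99% of the inputs. More generally, one expects that the acceptance probability of any $T$-query quantum algorithm can be estimated on most inputs with $T^{O(1)}$ classical queries. This statement is known as the *simulation conjecture*. It is specific to decision problems: Yamakawa and Zhandry [26] found a search problem with an exponential speedup on random inputs.

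The natural tool here is the polynomial method of Beals et al. [4], which views the acceptance probability as a bounded polynomial of degree at most $2T$. In the worst case, this method is by now well understood. Sherstov [23] proved that it obeys an XOR lemma and a strong direct product theorem, and Pednekar and Podder [21] recently proved that approximate degree is multiplicative under composition of total functions. Far less is known about what a bounded polynomial can do on typical inputs. In 2009, Aaronson and Ambainis [1] conjectured that every such polynomial has an influential variable, and they showed that this would imply the simulation conjecture. We review the progress on both conjectures below.

*Bounded polynomials.* For Boolean-valued $f$, the Aaronson–Ambainis conjecture follows from the inequality of O'Donnell, Saks, Schramm, and Servedio [19]. For general $f$, the work of Dinur, Friedgut, Kindler, and O'Donnell [10] gives a variable of influence $2^{-O(d)}(\operatorname{Var} f)^{O(1)}$; see also O'Donnell and Zhao [20]. To our knowledge, this exponential dependence on $d$ has not been improved in general. Better bounds are known when the Fourier coefficients have equal magnitude [16], [9], and for completely bounded block-multilinear forms [3]. Lovett and Zhang [15] developed an approach based on fractional certificates, and Bhattacharya [7] proved the conclusion for many random restrictions of $f$.

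*Quantum algorithms.* The bound of [10] yields a simulation with $2^{O(T)}$ classical queries [1]. Polynomial simulations are known for restricted algorithms, including those covered by [3] and those with a constant number of rounds of parallel queries, due to Blanc, Docter, Strassle, and Tan [8]. None of these results excludes an exponential speedup for an algorithm with unrestricted adaptivity.

**1.1. Our results.** Probabilities and expectations over $\{-1,+1\}^N$ are taken with respect to the uniform distribution. Decision trees are deterministic and may have real numbers at the leaves. All implied constants are absolute.

*Bounded polynomials.* Our main result replaces the exponential dependence on the degree with a quasipolynomial one.

THEOREM 1.1. *Let $f\colon\{-1,+1\}^N\to[-1,1]$ have degree at most $d$, where $d\geqslant1$. Then for an absolute constant $C$,*
$$\max_i \operatorname{Inf}_i(f)\geqslant\left(\frac{\operatorname{Var} f}{2d}\right)^{C\log 2d}.$$

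THEOREM 1.2. *For every such $f$ and every $\epsilon\in(0,1)$, there is a decision tree $h$ of depth $(2d/\epsilon)^{O(\log 2d)}$ with $\mathbf E[(f-h)^2]\leqslant\epsilon$.*

The conjecture itself asks for a constant in place of the exponent $C\log 2d$. We do not prove that stronger statement.

*Quantum query complexity.* Theorem 1.2 applies to acceptance probabilities. For them we give a second, shorter proof, with polynomial dependence on the error.

THEOREM 1.3. *Let $a\colon\{-1,+1\}^N\to[0,1]$ be the acceptance probability of a quantum algorithm with $T\geqslant1$ queries. Then for every $\epsilon\in(0,1)$, there is a decision tree $h$ of depth $(2T)^{O(\log 2T)}/\epsilon^3$ with $\mathbf E[(a-h)^2]\leqslant\epsilon$.*

COROLLARY 1.4. *Let $\delta\in(0,1)$. If a $T$-query quantum algorithm computes a Boolean function correctly with probability $s$ on a uniformly random input, then some decision tree of depth $(2T)^{O(\log 2T)}/\delta^6$ does so with probability at least $s-\delta$.*

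For example, $\operatorname{polylog} N$ quantum queries can always be replaced on random inputs by $2^{O((\log\log N)^2)}$ classical ones.

*Consequences for the polynomial method.* Classical hardness under the uniform distribution now implies a lower bound on approximate degree, even for partial functions. As in [23], $\deg_{1/5}(f)$ is the least degree of a polynomial that is within $1/5$ of $f$ on $\operatorname{dom} f$ and is bounded by $6/5$ on the whole hypercube.

COROLLARY 1.5. *For every $\delta\in(0,1)$, there is $c>0$ with the following property. Let $f$ be a partial Boolean function on $\{-1,+1\}^N$, and suppose that every decision tree of depth $D\geqslant1$ errs on more than $\delta2^N$ points of $\operatorname{dom} f$. Then $\deg_{1/5}(f)=\Omega(2^{c\sqrt{\log D}})$. Consequently, solving $n$ instances of $f$ with worst-case probability $2^{-\Omega(n)}$ requires $\Omega(n2^{c\sqrt{\log D}})$ quantum queries.*

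**1.2. Our techniques.** We attach to each variable $i$ a nonnegative function $q_i(x)$ that measures its importance on input $x$. For a quantum algorithm, $q_i$ is the query weight. For a polynomial $f$, it is the squared derivative $(\partial_i f)^2$. Suppose that every mean $w_i=\mathbf E q_i$ is small. The individual values $q_i(x)$ may still be large, at locations $i$ that vary with $x$. This is the main obstacle.

We reveal the bits of $x$ in random order and follow the conditional means of the $q_i$. After a $1-\Theta(1/d)$ fraction of the bits is revealed, a degree-$d$ polynomial has lost a constant fraction of its variance. On a logarithmic clock, this takes time $O(\log d)$. The rate at which the conditional means fluctuate is governed by the vectors
$$\theta_i=\frac{\mathbf E[q_i(x)\,x]}{\mathbf E[q_i(x)]}\in\mathbb R^N .$$
The classical level-one inequality [25] gives $\|\theta_i\|_2^2=O(\log(1/w_i))$ for small $w_i$. Applied to derivatives, that inequality underlies the noise sensitivity theorems of Benjamini, Kalai, and Schramm [5] and Keller and Kindler [14]. A pathwise approach to such results is due to Eldan and Gross [11]. For our purposes, the classical rate is too large, because it grows as the weights shrink.

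Our main technical contribution is a level-one inequality with rate $O(\log d)$, *regardless of how small the weights are*. It holds on average over $i$, with $i$ weighted by $w_i^2$. A rate of $O(\log d)$ sustained for time $O(\log d)$ accounts for the loss of $d^{O(\log d)}$ in our theorems.

To prove the inequality, we bias the input bits independently in the direction $\theta_i$. By convexity, this multiplies the mean of $q_i$ by $\exp(\Omega(\|\theta_i\|_2^2))$. We then show that such a gain can typically be no more than polynomial. For quantum algorithms, this follows from a hybrid argument in the style of Bennett, Bernstein, Brassard, and Vazirani [6]. For polynomials, we apply many biases at once and bound the sum of their individual effects by Markov's inequality, extending the block sensitivity argument of Nisan and Szegedy [17].

**1.3. Organization.** Section 2 fixes notation and recalls standard facts. Section 3 proves three general lemmas. Quantum algorithms are treated in Section 4, and bounded polynomials in Section 5. The last two sections are independent of each other.

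## 2. PRELIMINARIES

We write $\log$ and $\ln$ for the binary and natural logarithms. For $z\in[-1,1]^N$, let $\mu_z$ be the product distribution on $\{-1,+1\}^N$ with mean $z$. A function $\phi$ on the hypercube is identified with its multilinear extension,
$$\phi(z)=\mathop{\mathbf E}_{x\sim\mu_z}[\phi(x)].$$
In particular, if $\phi=h^2$ on the hypercube, then $\phi(z)$ means $\mathbf E_{\mu_z}[h^2]$ and not $h(z)^2$. The partial derivative with respect to the $j$th variable is denoted $\partial_j$.

A *restriction* is a point $\rho\in\{-1,0,+1\}^N$. The coordinates with $\rho_j=0$ are *free*. We write $\phi|_\rho$ for the induced function of the free variables. Its mean is $\phi(\rho)$.

**2.1. Fourier transform and influences.** Write $f=\sum_S\hat f(S)\prod_{i\in S}x_i$. The *influence* of variable $i$ is
$$\operatorname{Inf}_i(f)=\mathbf E[(\partial_if)^2]=\sum_{S\ni i}\hat f(S)^2 .$$
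If $f$ has degree at most $d$, then
$$\operatorname{Var} f\leqslant\sum_i\operatorname{Inf}_i(f)\leqslant d\operatorname{Var} f. \tag{2.1}$$

*Averaging* $f$ over a set $H$ of variables deletes the Fourier terms that meet $H$. This operation does not increase the degree, the supremum norm, or any influence. It makes the influences in $H$ zero, and it lowers the variance by at most $\sum_{i\in H}\operatorname{Inf}_i(f)$.

We will use one consequence of hypercontractivity [18, Thm. 9.22]: every $h$ of degree at most $d$ obeys
$$\mathbf E[h^2]^{1/2}\leqslant e^d\,\mathbf E|h|. \tag{2.2}$$

**2.2. Bounded polynomials.** The following inequalities are due to Markov and Chebyshev [22].

FACT 2.1. *Let $p$ be a univariate polynomial of degree at most $k$, with $|p|\leqslant M$ on an interval of length $\ell$. Then $|p'|\leqslant2k^2M/\ell$ on that interval. If the interval is $[-1,1]$, then also $|p(r)|\leqslant M(2r)^k$ for all $r\geqslant1$.*

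Bounds of the next kind are well known [2], [12].

FACT 2.2. *If $f\colon\{-1,+1\}^N\to[-1,1]$ has degree at most $d$, then for every $x\in\{-1,+1\}^N$,*
$$\sum_i|\hat f(\{i\})|\leqslant d^2,\qquad \sum_i|\partial_if(x)|\leqslant2d^2 .$$

*Proof.* For the first bound, apply Fact 2.1 to $u\mapsto f(u\sigma)$ at $u=0$, where $\sigma_i$ is the sign of $\hat f(\{i\})$. For the second, multiply the coordinates of $x$ in a set $S$ by $u$ and differentiate at $u=1$. This gives $|\sum_{i\in S}x_i\partial_if(x)|\leqslant d^2$. Take $S$ to index the positive terms and then the negative terms. ∎

**2.3. Query complexity.** A quantum algorithm with $T$ queries consists of a unit vector $\psi_0$, unitaries $U_1,\dots,U_T$, mutually orthogonal projections $\Pi_1,\dots,\Pi_N$, and a projection $\Pi_{\mathrm{acc}}$. Its states on input $x$ are $\psi_0(x)=\psi_0$ and
$$\psi_t(x)=U_tO_x\psi_{t-1}(x),\qquad O_x=I+\sum_j(x_j-1)\Pi_j .$$
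This covers the usual bit and phase oracles. The *acceptance probability* and the *query weights* are
$$a(x)=\|\Pi_{\mathrm{acc}}\psi_T(x)\|^2,\qquad q_i(x)=\frac1T\sum_{t=0}^{T-1}\|\Pi_i\psi_t(x)\|^2 .$$
Clearly $\sum_iq_i(x)\leqslant1$. By Beals et al. [4], $a$ has degree at most $2T$.

Restricting the input gives a $T$-query algorithm on the free variables, since the fixed phases can be absorbed into the $U_t$. Its acceptance probability and query weights are $a|_\rho$ and $q_i|_\rho$.

## 3. PREPARATORY WORK

We begin with two lemmas about biased inputs. The first shows that a suitable bias has a large effect, and the second limits the total effect of many biases. We then show how to build a decision tree from variables of large weight.

**3.1. Auxiliaries for biased inputs.** The following lemma uses the convexity behind entropic proofs of the level-one inequality; cf. [13].

LEMMA 3.1. *Let $\phi\colon\{-1,+1\}^N\to[0,\infty)$ have $\phi(0)>0$. Put $\theta_j=\partial_j\phi(0)/\phi(0)$. For a set $J$ of coordinates, let $z_j=\theta_j/2$ for $j\in J$ and $z_j=0$ otherwise. Then $z\in[-\frac12,\frac12]^N$ and*
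$$\phi(z)\geqslant\phi(0)\exp\Bigl(\frac14\sum_{j\in J}\theta_j^2\Bigr).$$

*Proof.* Let $\nu$ be the probability distribution proportional to $\phi$. Then $\theta_j=\mathbf E_\nu[x_j]\in[-1,1]$. Recall that $\ln(1+u)\geqslant u-u^2$ for $|u|\leqslant1/2$. By Jensen's inequality,
$$\frac{\phi(z)}{\phi(0)}=\mathop{\mathbf E}_\nu\Bigl[\prod_j(1+z_jx_j)\Bigr]\geqslant\exp\Bigl(\sum_j(z_j\theta_j-z_j^2)\Bigr)=\exp\Bigl(\frac14\sum_{j\in J}\theta_j^2\Bigr).\qquad∎$$

For a multilinear polynomial $g$, define
$$\Delta_zg=\frac{g(z)+g(-z)}2-g(0).$$

LEMMA 3.2. *Let $g\colon\{-1,+1\}^N\to[-M,M]$ have degree at most $k$, where $k\geqslant1$. Let $z_1,\dots,z_m\in[-\frac12,\frac12]^N$ and $B\geqslant1$ satisfy*
$$\sum_jz_{ij}^2\leqslant B\quad\text{for all }i,\qquad\qquad\sum_iz_{ij}^2\leqslant B\quad\text{for all }j.$$
*Put $\lambda=2k+2\ln(6N)$. Then*
$$\sum_{i=1}^m\Delta_{z_i}g\leqslant4k^2MB^3\lambda^6 .$$

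*Proof.* Call an entry $z_{ij}$ *large* if $|z_{ij}|>1/\lambda$, and *small* otherwise. Each row and each column has at most $B\lambda^2$ large entries. Greedy coloring therefore partitions the vectors into at most $B^2\lambda^4$ classes, so that no two vectors in a class have large entries in the same coordinate. It suffices to bound the sum over one class $I$ by $4k^2MB\lambda^2$.

For $s\in[0,1]$, let $\xi_i$ ($i\in I$) be independent random variables, equal to $+1$ and $-1$ with probability $s/2$ each and to $0$ otherwise. Put
$$Z=\sum_{i\in I}\xi_iz_i,\qquad p(s)=\mathbf E[g(Z)].$$
Here $g$ is evaluated as a polynomial on all of $\mathbb R^N$. Each monomial in the expansion of $g(Z)$ involves at most $k$ of the $\xi_i$, so $p$ is a polynomial of degree at most $k$. The event that two or more $\xi_i$ are nonzero has probability $O(s^2)$, whence
$$p'(0)=\sum_{i\in I}\Delta_{z_i}g. \tag{3.1}$$

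We now bound $p(s)$ for $0\leqslant s\leqslant1/(B\lambda^2)$. Let $Y_j$ be the contribution of the small entries to $Z_j$, and put $Y=\max_j|Y_j|$. Since $\cosh u-1\leqslant u^2$ for $|u|\leqslant1$,
$$\mathbf E[e^{\pm\lambda Y_j}]\leqslant\exp\Bigl(s\lambda^2\sum_iz_{ij}^2\Bigr)\leqslant e.$$
Thus $\mathbf E[e^{\lambda Y}]\leqslant6N$.

At most one large entry contributes to each $Z_j$, so that $\|Z\|_\infty\leqslant r$ for $r=\frac12+Y$. If $Y\leqslant1/2$, then $|g(Z)|\leqslant M$. If $Y>1/2$, then Fact 2.1 applied to $u\mapsto g(uZ/r)$ gives
$$|g(Z)|\leqslant M(1+2Y)^k\leqslant Me^{2kY}\leqslant\frac{Me^{\lambda Y}}{6N}.$$
Consequently, $|p|\leqslant2M$ on $[0,1/(B\lambda^2)]$. Fact 2.1 now yields $|p'(0)|\leqslant4k^2MB\lambda^2$, and the lemma follows from (3.1). ∎

**3.2. Auxiliaries for decision trees.** The next lemma is the greedy construction of Aaronson and Ambainis [1], stated for general weights. Query weights are used in a similar way in [8].

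LEMMA 3.3. *Let $g\colon\{-1,+1\}^N\to[-1,1]$, and let $q_1,\dots,q_N$ be nonnegative functions with $\sum_i\mathbf Eq_i\leqslant B$. Fix $\epsilon,\gamma>0$. Suppose that every restriction $\rho$ with $\operatorname{Var}(g|_\rho)>\epsilon$ has a free coordinate $i$ with $q_i(\rho)\geqslant\gamma$. Then there is a decision tree $h$ of depth at most $B/(\gamma\epsilon)$ with $\mathbf E[(g-h)^2]\leqslant2\epsilon$. Its leaf values are averages of values of $g$.*

*Proof.* Grow a tree by querying such a coordinate $i(\rho)$ at every node $\rho$ with $\operatorname{Var}(g|_\rho)>\epsilon$. Let $Q(x)$ be the number of queries made on $x$. Summing over the internal nodes,
$$\gamma\,\mathbf EQ\leqslant\sum_\rho\mathbf P[x\text{ reaches }\rho]\,q_{i(\rho)}(\rho)=\mathbf E\Bigl[\sum_{i\text{ queried on }x}q_i(x)\Bigr]\leqslant B .$$
Truncate the tree at depth $\lfloor B/(\gamma\epsilon)\rfloor$ and label each leaf $\rho$ with $g(\rho)$. The leaves created by truncation have total probability at most $\epsilon$, and the variance at each is at most $1$. At the other leaves, the variance is at most $\epsilon$. ∎

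## 4. QUANTUM QUERY COMPLEXITY

Throughout this section, we fix a $T$-query algorithm with acceptance probability $a$ and query weights $q_1,\dots,q_N$. We first bound its response to a bias. From this we derive the level-one inequality, and then the simulation.

**4.1. Stability under bias.** The point of the following hybrid argument is that its bound is quadratic in the bias and involves only the weights *before* the bias is applied.

LEMMA 4.1. *Let $\rho$ be a restriction, and put $w_j=q_j(\rho)$. For every $z\in[-1,1]^N$ supported on the free coordinates,*
$$\sum_i\Bigl(\sqrt{q_i(\rho+z)}-\sqrt{w_i}\Bigr)^2\leqslant2T^2\sum_jw_jz_j^2, \tag{4.1}$$
$$\Bigl(\sqrt{a(\rho+z)}-\sqrt{a(\rho)}\Bigr)^2\leqslant2T^2\sum_jw_jz_j^2. \tag{4.2}$$

*Proof.* Place the input in a register of $N$ qubits. For $y\in[-1,1]^N$, define
$$\Psi_t(y)=\sum_x\sqrt{\mu_y(x)}\;|x\rangle\otimes\psi_t(x).$$
Then
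$$q_i(y)=\frac1T\sum_{t<T}\|\Pi_i\Psi_t(y)\|^2,\qquad a(y)=\|\Pi_{\mathrm{acc}}\Psi_T(y)\|^2 .$$
Moreover, $\Psi_t(y)=U_tO\Psi_{t-1}(y)$, where $O=I+\sum_j(Z_j-I)\otimes\Pi_j$ and $Z_j|x\rangle=x_j|x\rangle$.

For free $j$, let $R_j$ be the plane rotation of qubit $j$ that takes $(\sqrt{1/2},\sqrt{1/2})$ to $(\sqrt{(1+z_j)/2},\sqrt{(1-z_j)/2})$. For other $j$, let $R_j=I$. The angle $\alpha_j$ of $R_j$ satisfies $|\alpha_j|\leqslant\pi/4$ and $|\sin2\alpha_j|=|z_j|$. Therefore,
$$\|Z_jR_j-R_jZ_j\|=2|\sin\alpha_j|\leqslant\sqrt2\,|z_j| .$$
The unitary $R=\bigotimes R_j$ commutes with all operators on the algorithm's register, and $\Psi_0(\rho+z)=R\Psi_0(\rho)$. Since the $\Pi_j$ are mutually orthogonal, every vector $\Phi$ obeys
$$\|(OR-RO)\Phi\|^2\leqslant2\sum_jz_j^2\,\|\Pi_j\Phi\|^2 .$$
Induction on $t$ and the Cauchy–Schwarz inequality give, for all $t\leqslant T$,
$$\|\Psi_t(\rho+z)-R\Psi_t(\rho)\|\leqslant\sum_{s<t}\Bigl(2\sum_jz_j^2\|\Pi_j\Psi_s(\rho)\|^2\Bigr)^{1/2}\leqslant\Bigl(2T^2\sum_jw_jz_j^2\Bigr)^{1/2}. \tag{4.3}$$
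Taking $t=T$ proves (4.2). Also, by the triangle inequality,
$$\Bigl(\sqrt{q_i(\rho+z)}-\sqrt{w_i}\Bigr)^2\leqslant\frac1T\sum_{t<T}\bigl\|\Pi_i\bigl(\Psi_t(\rho+z)-R\Psi_t(\rho)\bigr)\bigr\|^2 .$$
Summing over $i$ and applying (4.3) proves (4.1). ∎

**4.2. A level-one inequality.** We now play Lemma 4.1 against Lemma 3.1.

LEMMA 4.2. *Put $L=16\ln(6T^2)+1$. For every restriction $\rho$ with set of free coordinates $F$,*
$$\sum_{i=1}^N\sum_{j\in F}(\partial_jq_i(\rho))^2\leqslant L\sum_{i=1}^Nq_i(\rho)^2, \tag{4.4}$$
$$\sum_{j\in F}(\partial_ja(\rho))^2\leqslant8T^2\max_iq_i(\rho). \tag{4.5}$$

*Proof.* Put $w_i=q_i(\rho)$. If $w_i=0$, then $q_i|_\rho$ vanishes identically, so we ignore such $i$. For the others, put $\theta_{ij}=\partial_jq_i(\rho)/w_i$ for $j\in F$. Take $z=\epsilon e_j$ in (4.1), divide by $\epsilon^2$, and let $\epsilon\to0$. This gives
$$\sum_iw_i\theta_{ij}^2\leqslant8T^2w_j,\qquad j\in F. \tag{4.6}$$

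Fix $i$, and define
$$J_i=\{j\in F:w_j\leqslant8T^2w_i\},\qquad E_i=\sum_{j\in J_i}\theta_{ij}^2 .$$
Let $z$ be the bias that Lemma 3.1 provides for $q_i|_\rho$ and $J_i$. Then $\sum_jw_jz_j^2\leqslant2T^2w_iE_i$. By Lemma 3.1 and (4.1),
$$e^{E_i/8}\leqslant\sqrt{\frac{q_i(\rho+z)}{w_i}}\leqslant1+2T^2\sqrt{E_i}\leqslant6T^2e^{E_i/16}.$$
The last step uses $1+u\leqslant3(1+u^2/16)\leqslant3e^{u^2/16}$. Hence $E_i\leqslant L-1$.

The remaining coordinates are controlled by (4.6):
$$\sum_iw_i^2\sum_{j\in F\setminus J_i}\theta_{ij}^2\leqslant\sum_{j\in F}\frac{w_j}{8T^2}\sum_iw_i\theta_{ij}^2\leqslant\sum_jw_j^2 .$$
Adding the two contributions gives (4.4).

Finally, (4.2) and $a\leqslant1$ imply that $|a(\rho+z)-a(\rho)|\leqslant(8T^2\max_iw_i)^{1/2}\|z\|_2$. This bounds the gradient of $a$ along the free coordinates and proves (4.5). ∎

**4.3. Classical simulation.** Integrating Lemma 4.2 produces a variable of large mean weight.

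THEOREM 4.3. *For an absolute constant $C$,*
$$\max_i\mathbf Eq_i\geqslant(\operatorname{Var} a)^2\,(2T)^{-C\log2T}.$$

*Proof.* For $t\in[0,1)$, let $\rho$ be a random restriction in which each coordinate, independently, is free with probability $1-t$ and is otherwise a uniformly random sign. For any function $g$, put
$$\mathcal S_g(t)=\mathbf E[g(\rho)^2]=\sum_St^{|S|}\hat g(S)^2 .$$
Since $\partial_jg$ does not depend on the $j$th coordinate,
$$\mathbf E\Bigl[\sum_{j\text{ free}}(\partial_jg(\rho))^2\Bigr]=(1-t)\sum_j\sum_{S\ni j}t^{|S|-1}\hat g(S)^2=(1-t)\,\mathcal S_g'(t). \tag{4.7}$$

Let $\mathcal S=\sum_i\mathcal S_{q_i}$. By (4.4) and (4.7), $(1-t)\mathcal S'(t)\leqslant L\,\mathcal S(t)$. Thus $(1-t)^L\mathcal S(t)$ is nonincreasing. For $t\leqslant t_0=1-1/(4T)$, it follows that
$$\mathcal S(t)\leqslant(4T)^L\sum_i(\mathbf Eq_i)^2\leqslant(4T)^L\max_i\mathbf Eq_i. \tag{4.8}$$

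By (4.5), (4.7), and the Cauchy–Schwarz inequality, $(1-t)\mathcal S_a'(t)\leqslant8T^2\sqrt{\mathcal S(t)}$. Integrating and using (4.8),
$$\mathcal S_a(t_0)-\mathcal S_a(0)\leqslant8T^2\ln(4T)\,(4T)^{L/2}\bigl(\max_i\mathbf Eq_i\bigr)^{1/2}.$$
On the other hand, $a$ has degree at most $2T$ and $t_0^{2T}\geqslant1/2$. The left member is therefore at least $\frac12\operatorname{Var} a$. Since $L=O(\log2T)$, the theorem follows. ∎

*Proof of Theorem* 1.3. Theorem 4.3 applies to every restriction of the algorithm. Hence the hypothesis of Lemma 3.3 holds with $g=a$, $B=1$, error parameter $\epsilon/2$, and $\gamma=(\epsilon/2)^2(2T)^{-C\log2T}$. ∎

*Proof of Corollary* 1.4. Take $\epsilon=\delta^2$ in Theorem 1.3. The resulting tree $h$ has values in $[0,1]$ and satisfies $\mathbf E|a-h|\leqslant\delta$. Accept when $h(x)$ exceeds a uniformly random threshold in $[0,1]$. This succeeds with probability at least $s-\delta$, and the threshold can be fixed without lowering that probability. ∎

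## 5. BOUNDED POLYNOMIALS

An arbitrary bounded polynomial has no query weights, so we use its squared derivatives instead. Lemma 3.2 replaces the hybrid argument. The resulting inequality has an additive error proportional to the largest influence. To control this error, we will average out any variable whose influence grows too quickly.

**5.1. A level-one inequality.**

LEMMA 5.1. *Let $d\geqslant1$ and $\eta\in(0,1)$. Put*
$$K=\frac{8d^2}{\eta},\qquad\lambda=4d+2\ln(6N),\qquad L=4\ln\frac{2048\,d^8K^3\lambda^6}{\eta}.$$
*Let $f\colon\{-1,+1\}^N\to[-1,1]$ have degree at most $d$ and all influences at most $\gamma$, where $\gamma>0$. Define $q_i=(\partial_if)^2$ on the hypercube, and put $w_i=q_i(0)=\operatorname{Inf}_i(f)$. Then*
$$\sum_{i,j}(\partial_jq_i(0))^2\leqslant L\sum_iw_i^2+\eta\gamma .$$

*Proof.* As before, ignore the indices with $w_i=0$ and put $\theta_{ij}=\partial_jq_i(0)/w_i$. We must bound $\sum_iw_i^2\|\theta_i\|_2^2$.

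Write $\partial_if=h_0+x_jh_1$, where $h_0$ and $h_1=\partial_j\partial_if$ do not depend on $x_j$. Then $\partial_jq_i(0)=2\,\mathbf E[h_0h_1]$ and $\mathbf E[h_0^2]\leqslant w_i$. By the Cauchy–Schwarz inequality,
$$w_i\theta_{ij}^2\leqslant4\,\mathbf E[(\partial_j\partial_if)^2]\leqslant4\sum_{S\ni i,j}\hat f(S)^2 .$$
Summing over $j$ and over $i$, respectively, gives
$$\|\theta_i\|_2^2\leqslant4d,\qquad\qquad\sum_iw_i\theta_{ij}^2\leqslant4dw_j\leqslant4d\gamma. \tag{5.1}$$

The indices with $\|\theta_i\|_2^2\leqslant L$ contribute at most $L\sum w_i^2$. By (5.1) and (2.1), those with $w_i<\gamma/K$ contribute at most
$$\frac\gamma K\cdot4d\sum_iw_i\leqslant\frac{4d^2\gamma}K=\frac{\eta\gamma}2 .$$
The remaining indices form the set
$$I=\{i:w_i\geqslant\gamma/K\text{ and }\|\theta_i\|_2^2>L\}$$
and contribute at most $4d\gamma\sum_{i\in I}w_i$. It therefore suffices to prove that
$$\sum_{i\in I}w_i\leqslant\frac\eta{8d}. \tag{5.2}$$

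For $i\in I$, put $z_i=\theta_i/2$. By (5.1), these vectors satisfy the hypothesis of Lemma 3.2 with $B=dK$, as does every subfamily. Lemma 3.1 and the nonnegativity of $q_i$ show that
$$\Delta_{z_i}q_i\geqslant w_i\Bigl(\frac{e^{L/4}}2-1\Bigr)\geqslant\frac{e^{L/4}}4\,w_i. \tag{5.3}$$

For $\sigma\in\{-1,+1\}^I$, define $g_\sigma=\sum_{l\in I}\sigma_lq_l$. This function has degree at most $2d$. Since $|\partial_lf|\leqslant1$, Fact 2.2 shows that $|g_\sigma|\leqslant2d^2$. By Lemma 3.2,
$$\sum_{i\in I:\,\sigma_i=1}\Delta_{z_i}g_\sigma\leqslant32\,d^7K^3\lambda^6 .$$
Now average over uniformly random $\sigma$. The terms $\Delta_{z_i}q_l$ with $l\neq i$ cancel, leaving
$$\frac12\sum_{i\in I}\Delta_{z_i}q_i\leqslant32\,d^7K^3\lambda^6 .$$
Combined with (5.3), this gives $\sum_{i\in I}w_i\leqslant256\,d^7K^3\lambda^6e^{-L/4}=\eta/(8d)$, which is (5.2). ∎

**5.2. Influential variables.** The rate $L$ in Lemma 5.1 depends on $\log\log N$. To remove this dependence, we use a weak form of the junta theorem of Dinur et al. [10].

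PROPOSITION 5.2. *Let $f\colon\{-1,+1\}^N\to[-1,1]$ have degree at most $d$ and variance $v>0$. Then $f$ can be averaged over all but $16d^5e^{2d}/v^2$ of its variables so that the variance remains at least $v/2$.*

*Proof.* Put $\kappa=(v/(4d^2e^d))^2$ and $H=\{i:\operatorname{Inf}_i(f)<\kappa\}$. By (2.1), at most $d/\kappa$ variables lie outside $H$. By (2.2) and Fact 2.2,
$$\sum_{i\in H}\operatorname{Inf}_i(f)\leqslant\sqrt\kappa\;e^d\sum_i\mathbf E|\partial_if|\leqslant\frac v2 .$$
It remains to average over $H$. ∎

*Proof of Theorem* 1.1. We may assume that $f$ is nonconstant. Apply Proposition 5.2, discard the averaged variables, and add dummy variables so that $2d$ divides $N$. These steps increase no influence and lose at most half of the variance, which affects only the constant $C$. We may thus assume that
$$\log N=O\bigl(d+\log(1/v)\bigr),\qquad\text{where }v=\operatorname{Var} f.$$
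Put $\tau=\max_i\operatorname{Inf}_i(f)\leqslant1$ and $\eta=v/(8d)$, and let $L$ be as in Lemma 5.1. Then $L=O(\log(2d/v))$. By adding dummy variables, we may use the same $L$ for functions of fewer than $N$ variables.

Put $m=N/(2d)$, and define thresholds by
$$\gamma_N=\sqrt\tau,\qquad\gamma_{n-1}=\Bigl(1+\frac Ln\Bigr)\gamma_n\quad(m<n\leqslant N).$$
Since $\sum_{n=m+1}^N1/n\leqslant\ln2d$,
$$\gamma_n\leqslant\sqrt\tau\,(2d)^L\qquad(m\leqslant n\leqslant N). \tag{5.4}$$

We construct random functions $f_N=f,\ f_{N-1},\dots,f_m$, where $f_n$ has $n$ variables. To obtain $f_{n-1}$ from $f_n$:

(i) choose one of the $n$ variables uniformly at random and set it to a uniformly random sign, giving a function $f'$;

(ii) average $f'$ over $H=\{i:\operatorname{Inf}_i(f')>\gamma_{n-1}\}$, retaining the members of $H$ as dummy variables.

Each $f_n$ is bounded by $1$, has degree at most $d$, and has all influences at most $\gamma_n$. Define
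$$P_n=\frac1{\gamma_n}\sum_i\operatorname{Inf}_i(f_n)^2 .$$

CLAIM 5.3. *For $m<n\leqslant N$,*
$$\operatorname{Var} f_n-P_n\leqslant\mathbf E\bigl[\operatorname{Var} f_{n-1}-P_{n-1}\mid f_n\bigr]+\frac{\eta+d^2\sqrt{\gamma_n}}n .$$

CLAIM 5.4. $\mathbf E[\operatorname{Var} f_m]\leqslant v/2$.

We prove the claims below. Take expectations in Claim 5.3 and sum over $n$. In view of $P_m\geqslant0$, Claim 5.4, and (5.4),
$$v-P_N\leqslant\frac v2+\bigl(\eta+d^2\tau^{1/4}(2d)^{L/2}\bigr)\ln2d .$$
By (2.1), $P_N\leqslant d\sqrt\tau$. Also, $\ln2d\leqslant2d$, so that $\eta\ln2d\leqslant v/4$. It follows that
$$\frac v4\leqslant3d^3\,\tau^{1/4}(2d)^{L/2}.$$
Hence $\tau\geqslant(v/(12d^3))^4(2d)^{-2L}$. Since $L=O(\log(2d/v))$, this is at least $(v/2d)^{C\log2d}$ for an absolute constant $C$. ∎

*Proof of Claim* 5.3. Condition on $f_n$, and define $q_i$ and $w_i$ from $f_n$ as in Lemma 5.1. If step (i) sets variable $j$ to $b$, then
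$$\operatorname{Inf}_i(f')=w_i+b\,\partial_jq_i(0),\qquad i\neq j. \tag{5.5}$$
Averaging over $j$ and $b$ and applying Lemma 5.1,
$$\mathbf E\Bigl[\sum_i\operatorname{Inf}_i(f')^2\Bigr]\leqslant\Bigl(1+\frac Ln\Bigr)\sum_iw_i^2+\frac{\eta\gamma_n}n\leqslant\gamma_{n-1}\Bigl(P_n+\frac\eta n\Bigr). \tag{5.6}$$

Step (ii) lowers the variance by at most
$$\sum_{i\in H}\operatorname{Inf}_i(f')\leqslant\frac1{\gamma_{n-1}}\sum_{i\in H}\operatorname{Inf}_i(f')^2 .$$
It also leaves $P_{n-1}\leqslant\gamma_{n-1}^{-1}\sum_{i\notin H}\operatorname{Inf}_i(f')^2$. Adding these two bounds and using (5.6),
$$\mathbf E\bigl[\operatorname{Var} f'-\operatorname{Var} f_{n-1}+P_{n-1}\bigr]\leqslant P_n+\frac\eta n. \tag{5.7}$$

Finally, $|\hat f_n(\{j\})|\leqslant\sqrt{\gamma_n}$ for all $j$. By the law of total variance and Fact 2.2,
$$\operatorname{Var} f_n-\mathbf E[\operatorname{Var} f']=\frac1n\sum_j\hat f_n(\{j\})^2\leqslant\frac{d^2\sqrt{\gamma_n}}n. \tag{5.8}$$
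The claim is the sum of (5.7) and (5.8). ∎

*Proof of Claim* 5.4. By (5.5), step (i) multiplies the expected total influence by $1-1/n$. Step (ii) does not increase it. Using (2.1) twice,
$$\mathbf E[\operatorname{Var} f_m]\leqslant\mathbf E\Bigl[\sum_i\operatorname{Inf}_i(f_m)\Bigr]\leqslant\frac mN\sum_i\operatorname{Inf}_i(f)\leqslant\frac1{2d}\cdot dv=\frac v2 .\qquad∎$$

**5.3. Decision trees and approximate degree.** The remaining results of the Introduction now follow.

*Proof of Theorem* 1.2. Put $q_i=(\partial_if)^2$, so that $q_i(\rho)=\operatorname{Inf}_i(f|_\rho)$ for every free coordinate $i$. Theorem 1.1 applies to every restriction of $f$. Hence the hypothesis of Lemma 3.3 holds with $g=f$, $B=d$, error parameter $\epsilon/2$, and $\gamma=(\epsilon/4d)^{C\log2d}$. ∎

*Proof of Corollary* 1.5. The hypothesis forces $f$ to be nonconstant. Let $p$ be an approximating polynomial of degree $d=\deg_{1/5}(f)\geqslant1$. Then $5p/6$ is bounded by $1$, and on $\operatorname{dom} f$ it has the sign of $f$ and magnitude at least $2/3$.

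Apply Theorem 1.2 to $5p/6$ with $\epsilon=4\delta/9$. The sign of the resulting tree errs on at most $\delta2^N$ points of $\operatorname{dom} f$. Therefore $D\leqslant(2d/\delta)^{O(\log2d)}$, which gives the bound on $d$.

For the last assertion, Sherstov [23, Thm. 1.5] proved that solving $n$ instances of a total or partial function $f$ with worst-case probability $2^{-\Omega(n)}$ requires $\Omega(n\deg_{1/5}(f))$ quantum queries. ∎
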